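# Which two-dimensional conformal field theories admit a boundary?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional conformal net admits a conformal boundary condition if and only if its left and right central charges are equal. Neither rationality nor a relation between the two chiral algebras is assumed. We classify all conformal boundary conditions by an explicit convex set of states on the bulk algebras. We then prove that boundary conditions with a finite partition function face a further obstruction. If a rational theory has one, even one preserving only the Virasoro algebra, then its left and right modular categories are Witt equivalent.

## 1. Introduction

### 1.1 Previous results

Longo and Rehren [LR2] defined boundary conformal field theory (BCFT) in terms of nets of von Neumann algebras on a half-plane. Carpi, Kawahigashi and Longo [CKL] asked how to add a boundary to any two-dimensional CFT. They solved the problem for irreducible extensions of $A\otimes A$ with $A$ completely rational, and for boundaries preserving $A$. Related results in the same rational setting are due to Kong and Runkel [KR] and to Bischoff, Kawahigashi and Longo [BKL]. In particular, they show that a modular invariant bulk theory can be recovered from its boundary.

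Less is known without rationality. Del Vecchio and Giorgetti [DG] construct transmissive boundaries for a class of infinite-index extensions. Gui [G2] constructs the Cardy-type open/closed theory of an arbitrary chiral net; there the bulk is an output of the construction. The free boson has been analysed in physics [GR, J].

For a general given bulk, $c_L=c_R$ is known to be necessary [JSY, HOW]. Its sufficiency was conjectured by Hellerman, Orlando and Watanabe [HOW]; see also Möller and Rayhaun [MR, Conjecture 6.3]. Liu and Ye [LY] argued on physical grounds that this conjecture is false, because a boundary should force the two chiral halves of a rational theory to be Witt equivalent.

We prove that the conjecture is true for boundary conditions in the sense of Longo and Rehren. We also prove that the Witt obstruction holds for boundary conditions with a finite partition function.

### 1.2 Definitions

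We use light-ray coordinates $t\pm x$. A double cone is a product $O=I\times J$ of bounded open intervals. Let $\mathcal K_+$ be the set of double cones with $\sup J<\inf I$, that is, with closure in the half-plane $x>0$. For $O\in\mathcal K_+$ put
$$K_O=(\sup J,\inf I),\qquad L_O=(\inf J,\sup I).$$
We call $K_O$ the *gap* of $O$.

Let $G$ be the universal cover of the Möbius group, acting diagonally. A pair $(g,O)$ is *admissible* if some path $g_s$ from $1$ to $g$ has $g_sO\in\mathcal K_+$ for all $s$.

Throughout, $B$ is a two-dimensional conformal net in the sense of [KL, §2]. It is local and diffeomorphism covariant, has positive energy and a unique vacuum, and acts on a separable Hilbert space. Its stress tensors $T_L,T_R$ have central charges $c_L,c_R>0$. We write $\alpha_g:B(O)\to B(gO)$ for the diagonal action of a Möbius transformation or a diffeomorphism. The net is *split* if there is a type I factor between $B(O)$ and $B(\tilde O)$ whenever $O\Subset\tilde O$.

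A *chiral subnet* of $B$ is a conformal net $A$ on $S^1=\mathbb R\cup\{\infty\}$, together with an identification of $A\otimes A$ with a covariant subnet of $B$ whose stress tensors are $T_L,T_R$. We write $a^L=a\otimes1$ and $a^R=1\otimes a$. If $c_L=c_R=c$, the Virasoro net $\mathrm{Vir}_c$ is a chiral subnet.

**Definition 1.** A *conformal boundary condition* for $B$ is a quadruple $(H,\pi,U,\Omega)$ with the following properties.

1. $\pi=(\pi_O)_{O\in\mathcal K_+}$ is a family of normal representations of the algebras $B(O)$ on $H$, compatible with inclusions.
2. No energy crosses the boundary: $\pi(e^{iT_L(f)})=\pi(e^{iT_R(f)})$ for all real $f\in C_c^\infty(\mathbb R)$.
3. $U$ is a positive energy representation of $G$, and $\operatorname{Ad}U(g)\circ\pi_O=\pi_{gO}\circ\alpha_g$ for admissible $(g,O)$.
4. $\Omega$ is a $U$-invariant unit vector, cyclic for each $\pi_O(B(O))$.

It *preserves* a chiral subnet $A$ if $\pi(a^L)=\pi(a^R)$ for all $a\in A(X)$ and all bounded intervals $X$. It is *elementary* if $\Omega$ spans the $U$-invariant vectors. It is *compact* if $\operatorname{Tr}e^{-\beta L_0}<\infty$ for some $\beta>0$, where $L_0$ generates the rotations in $U$.

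The elementary boundary conditions preserving $A$ are the Longo–Rehren BCFT nets based on $A$, equipped with a covariant local isomorphism to $B$ as in [CKL]. The one axiom of [LR2, Definition 2.2] not evident from Definition 1, joint irreducibility, is checked in §4.

**Definition 2.** Let $\omega_0$ be the vacuum state of a chiral subnet $A$. An *$A$-boundary state* of $B$ is a family $\omega=(\omega_O)_{O\in\mathcal K_+}$ of normal states on the $B(O)$, compatible with inclusions, such that:

- **(S1)** $\omega_{I\times J}(a_1^La_2^R)=\omega_0(a_1a_2)$ for $a_1\in A(I)$ and $a_2\in A(J)$;
- **(S2)** $\omega_{gO}\circ\alpha_g=\omega_O$ for admissible $(g,O)$.

Definition 2 contains no spectrum condition and no common Hilbert space.

### 1.3 New results

**Theorem A (existence).** *$B$ has a conformal boundary condition if and only if $c_L=c_R$. For every chiral subnet $A$ there is one preserving $A$. If $B$ is split, it can be chosen elementary.*

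The net $A_L\otimes A_R$ is split for any two conformal nets $A_L,A_R$ on $S^1$. So, in unfolded language, any two chiral conformal nets with the same central charge are joined by an elementary topological interface.

**Theorem B (classification).** *Let $A$ be a chiral subnet of $B$.*

1. *Taking vacuum expectation values is a bijection from unitary equivalence classes of boundary conditions preserving $A$ to $A$-boundary states.*
2. *The elementary boundary conditions correspond to the extreme boundary states.*
3. *If $B$ is split, every boundary state is an integral of extreme ones.*
4. *Let $A\otimes A\subset C\subset B$ be a covariant subnet. Every $A$-boundary state of $C$ extends to one of $B$. If $B$ is split, every extreme one has an extreme extension.*

For $A=\mathrm{Vir}_c$ this covers all conformal boundary conditions, including those that break the extended chiral symmetry.

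The *boundary net* of a boundary condition is the one-dimensional, generally nonlocal net
$$F(X)=\bigvee_{L_O\subset X}\pi_O(B(O)),\qquad X\subset\mathbb R\text{ a bounded interval}.$$

For points $x_1<x_2<\cdots$ write $B_{ij}=B\big((x_i,x_j)\times(-x_j,-x_i)\big)$. This is the algebra of the time-zero interval $(x_i,x_j)$. Call $B$ *$\mu$-finite* if it is split, is strongly additive ($B_{12}\vee B_{23}=B_{13}$), and satisfies
$$\mu=[\,B_{23}'\cap B_{14}:B_{12}\vee B_{34}\,]<\infty .$$
This definition does not ask the chiral parts of $B$ to be rational. In the rational case, $\mu=1$ expresses modular invariance [BKL].

**Theorem C (the bulk from the boundary).** *Let $B$ be $\mu$-finite. For every elementary conformal boundary condition,*
$$\pi_O(B(O))\subset F(K_O)'\cap F(L_O)$$
*is an irreducible subfactor of index $\lambda\le\mu$. If the boundary condition is compact, then $\lambda^2=\mu$.*

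*In particular, every net with $\mu=1$ and $c_L=c_R$ is isomorphic on the half-plane to the net of relative commutants $F(K_O)'\cap F(L_O)$ of a one-dimensional net.*

**Theorem D (Witt obstruction).** *Suppose $B$ has a covariant subnet $A_L\otimes A_R$ containing both stress tensors, with $A_L$ and $A_R$ completely rational. If $B$ has a compact conformal boundary condition, then $\operatorname{Rep}A_L$ and $\operatorname{Rep}A_R$ are Witt equivalent. That is, $\operatorname{Rep}A_L\boxtimes(\operatorname{Rep}A_R)^{\mathrm{rev}}$ is a Drinfeld centre.*

The boundary condition in Theorem D need not preserve any rational chiral algebra.

**Corollary E.** *Let $\Lambda_L,\Lambda_R$ be nonzero positive definite even lattices, and let $B=A_{\Lambda_L}\otimes A_{\Lambda_R}$ be the product of their nets. Then $B$ has an elementary conformal boundary condition if and only if the ranks agree. It has a compact one if and only if $\Lambda_L\otimes\mathbb Q$ and $\Lambda_R\otimes\mathbb Q$ are isometric.*

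For example, the theory with $\Lambda_L=\sqrt2\,\mathbb Z$ and $\Lambda_R=2\mathbb Z$, considered in [LY], has an elementary boundary condition but no compact one. So compactness cannot be added to Theorem A. We do not decide whether Witt equivalence together with $c_L=c_R$ always gives a compact boundary condition. That question is closely related to the orbifold equivalence conjecture of [MR].

## 2. Quoted facts

Let $A$ be a conformal net on $S^1$, with vacuum representation $(H_0,U_0,\Omega_0)$ and stress tensor $T$. For an interval $X$, let $X'$ be the interior of its complement in $S^1$. Write $\delta_t(x)=e^tx$.

**(F1)** $A$ is additive and has the Reeh–Schlieder and Bisognano–Wichmann properties. It is split [MTW]. Hence $a_1\otimes a_2\mapsto a_1a_2$ extends to a normal isomorphism $A(I)\bar\otimes A(J)\to A(I)\vee A(J)$ when $\bar I\cap\bar J=\emptyset$.

**(F2)** A diffeomorphism $h$ supported in $X$ is implemented by a unitary $u(h)\in A(X)$, defined up to a phase. The group $e^{isT(f)}$ implements the flow of $f$. If $f\ge0$, then $T(f)$ is bounded below [FH].

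**(F3)** Every locally normal representation $\sigma$ of $A$ on $S^1$ carries a continuous projective representation of the universal cover of $\mathrm{Diff}_+(S^1)$ in which each localized $h$ acts by $\sigma(u(h))$ ([He]; [G1, Theorem 2.2]). Its restriction to $G$ lifts uniquely to a unitary representation $U_\sigma$. This representation has positive energy [W, Theorem 3.8].

**(F4)** The $B(O)$ are type III factors, and $B(O)=\bigvee_{O_1\Subset O}B(O_1)$. For a chiral subnet $A$ and $h\in\mathrm{Diff}_c(\mathbb R)$, we have $\alpha_h=\operatorname{Ad}u(h)^Lu(h)^R$. The algebra $A(X)^L$ commutes with $B(I\times J)$ if $X\cap I=\emptyset$, and similarly on the right. For a covariant subnet $C$, the Bisognano–Wichmann property and Takesaki's theorem give faithful normal conditional expectations $\varepsilon_O:B(O)\to C(O)$. They are compatible with inclusions and with the Möbius action. See [KL, §2].

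**(F5)** In a positive energy representation of $G$, a vector fixed by all translations, or by all dilations, is fixed by $G$.

**(F6)** Let $V(s)$ be a unitary group with positive generator, fixing a vector $\Omega$ that is cyclic for a von Neumann algebra $M$.

- If $V$ normalizes $M$, then $V(s)\in M$ (Borchers–Araki; see [BR]).
- Suppose $\Omega$ is also separating, with modular operator $\Delta$. If $V(s)MV(s)^*\subset M$ for $\pm s\ge0$, then $\Delta^{it}V(s)\Delta^{-it}=V(e^{\mp2\pi t}s)$ [Bo].

Indices are minimal indices. They are multiplicative in towers and tensor products, and are unchanged on passing to commutants [Lo].

## 3. Reconstruction from a boundary state

Say that $O=I\times J$ *avoids* an interval $X\subset S^1$ if $X\cap(I\cup J)=\emptyset$.

**Proposition 3.** *Every $A$-boundary state $\omega$ is the vacuum state of a boundary condition $(H,\pi,U,\Omega)$ preserving $A$. Moreover, there is a representation $\sigma$ of $A$ on $S^1$, acting on $H$, such that:*

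- *$\sigma(a)=\pi(a^L)=\pi(a^R)$ on bounded intervals;*
- *$\sigma(A(X))$ commutes with $\pi_O(B(O))$ whenever $O$ avoids $X$;*
- *$U=U_\sigma$, and for all $h\in\mathrm{Diff}_c(\mathbb R)$ and $O\in\mathcal K_+$,*
$$\operatorname{Ad}\sigma(u(h))\circ\pi_O=\pi_{hO}\circ\alpha_h.\tag{1}$$

*Proof.* Let $(H_O,\pi_O,\Omega_O)$ be the GNS triple of $\omega_O$. By (S1) and (F1), the map
$$a_1a_2\Omega_0\mapsto\pi_O(a_1^La_2^R)\Omega_O$$
identifies $H_0$ with a subspace of $H_O$, on which $\pi_O(a_1^La_2^R)$ acts as $a_1a_2$. For $O\subset\tilde O$ there is a canonical isometry $H_O\to H_{\tilde O}$. It is the identity on $H_0$.

**Step 1: these isometries are surjective.** In [CKL] this is where finite index is used. We use the energy inequality in (F2) instead.

Fix $\tilde O=\tilde I\times\tilde J$. For $O=I\times J\Subset\tilde O$ put
$$V(O)=\overline{\pi_{\tilde O}(B(O))\Omega_{\tilde O}}=\overline{\operatorname{span}}\;\pi_{\tilde O}(B(O))H_0 .$$
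Take $0\le f\in C_c^\infty(\tilde I)$ vanishing at one endpoint of $I$. Let $h_s$ be its flow and put $W(s)=\pi_{\tilde O}(e^{isT_L(f)})$. Since $W(s)H_0=H_0$,
$$W(s)V(I\times J)=V(h_sI\times J).$$

For all $s$ of one sign we have $h_sI\subset I$, and hence $W(s)V(O)\subset V(O)$. So for $\xi\in V(O)$ and $\eta\perp V(O)$, the function $\langle\eta,W(s)\xi\rangle$ vanishes on a half-line. The generator of $W$ is bounded below, by (F2) and normality of $\pi_{\tilde O}$. The function is therefore the continuous boundary value of a function holomorphic in the upper half-plane, and it vanishes identically. Thus $V(h_sI\times J)=V(I\times J)$ for all real $s$.

Such flows move one endpoint of $I$ at a time to any allowed position in $\tilde I$. The same argument applies to $J$. So $V(O)$ does not depend on $O\Subset\tilde O$. By (F4) it equals $H_{\tilde O}$.

**Step 2: a common Hilbert space.** If the gaps of $O_1$ and $O_2$ meet, the smallest double cone containing both lies in $\mathcal K_+$. Step 1 then gives a unitary $j(O_2,O_1):H_{O_1}\to H_{O_2}$, which may be computed in any element of $\mathcal K_+$ containing both. If three gaps have a common point, it follows that
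$$j(O_3,O_2)\,j(O_2,O_1)=j(O_3,O_1).\tag{2}$$

Choose $Q_n\in\mathcal K_+$ with gap $(-n,n)$, and put $H=H_{Q_1}$. Identify $H_O$ with $H$ by $j(Q_1,Q_n)j(Q_n,O)$ for large $n$. By (2) this does not depend on $n$, and every $j(O_2,O_1)$ becomes the identity.

We now have compatible representations $\pi_O$ on a single space $H\supset H_0$. The vector $\Omega=\Omega_0$ is cyclic for each $\pi_O(B(O))$ and induces $\omega_O$.

**Step 3: reflection at the boundary.** Let $X$ be bounded and $a\in A(X)$. Choose $O=I\times J$ with $\bar X\subset K_O$. The double cones $X\times J$ and $O$ lie in a common element of $\mathcal K_+$, so $\pi(a^L)$ commutes with $\pi_O(B(O))$ by (F4). Using $I\times X$, so does $\pi(a^R)$. Both operators send $\Omega$ to $a\Omega_0$. By cyclicity they are equal; call this operator $\sigma(a)$.

Now let $O=I\times J$ be any double cone in $\mathcal K_+$ avoiding $X$. Then $\sigma(a)$ commutes with $\pi_O(B(O))$. To see this, use $a^L$ if $\bar X$ lies to the right of $\bar J$, use $a^R$ if $\bar X$ lies to the left of $\bar I$, and otherwise use additivity. Since $\sigma(a)$ acts as $a$ on $H_0$, we obtain
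$$\sigma(a)\,\pi_O(b)\xi=\pi_O(b)\,a\xi\qquad(b\in B(O),\ \xi\in H_0).\tag{3}$$

**Step 4: extension of $\sigma$ to the circle.** Let $\Phi_O(b)$ be the compression of $\pi_O(b)$ to $H_0$. By Step 3 it commutes with $A(X)$ for every bounded $X$ avoided by $O$.

On a dense set of vectors, the matrix elements of $\Phi_O(b)$ are the numbers $\omega_O(y_1^*by_2)$ with $y_1,y_2\in A(I)\otimes A(J)$. So (S2) gives
$$\Phi_{gO}(\alpha_g(b))=U_0(g)\Phi_O(b)U_0(g)^*$$
for admissible $(g,O)$. Take for $g$ a small nontrivial rotation, and for $X$ a small bounded neighbourhood of $g\infty$. Then $\Phi_O(b)$ commutes with $A(g^{-1}X)$, and $g^{-1}X$ is a neighbourhood of $\infty$. By additivity, $\Phi_O(b)$ commutes with $A(L_O')$.

The representation $\pi_O$ is the minimal Stinespring dilation of $\Phi_O$. By Arveson's commutant lifting theorem [Ar, Theorem 1.3.1], formula (3) defines a normal representation of $\Phi_O(B(O))'$ on $H$ that commutes with $\pi_O(B(O))$. For an interval $X$ with $\infty\in\bar X$, define $\sigma$ on $A(X)$ in this way, using any $O$ that avoids $X$.

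Nested choices of $O$ give the same result, by cyclicity. Any two choices $O_1,O_2$ are linked by a chain of nested ones. Indeed, after shrinking them we can choose $O_3$ with $L_{O_3}\subset X'$ and $K_{O_3}\supset L_{O_1}\cup L_{O_2}$. The smallest double cone containing $O_k$ and $O_3$ then lies in $\mathcal K_+$ and avoids $X$.

So (3) holds for every interval $X\subset S^1$ and every $O$ avoiding it. In particular, $\sigma$ is compatible with inclusions of intervals. It is therefore a representation of $A$ on $S^1$, and it restricts to the vacuum representation on $H_0$. By (F3), $U:=U_\sigma$ has positive energy and fixes $\Omega$.

**Step 5: proof of (1).** First let $h$ be supported in an interval $X$ shorter than $K_O$. Then $\bar X$ meets at most one of $\bar I,\bar J$. If it meets neither, both sides of (1) equal $\pi_O$.

Suppose it meets $\bar I$. Let $\tilde I$ be the smallest interval containing $I\cup X$, so that $\tilde O=\tilde I\times J\in\mathcal K_+$. Then $\sigma(u(h))=\pi_{\tilde O}(u(h)^L)$, while $u(h)^R$ commutes with $B(O)$. This gives (1). The case of $\bar J$ is symmetric.

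For general $h$, the gaps of the images of $O$ along the isotopy $(1-s)\,\mathrm{id}+sh$ have length at least some $\ell>0$. Subdivide the isotopy and fragment each piece. This writes $h=h_n\cdots h_1$, where each $h_k$ is supported in an interval shorter than $\ell/2$ and each $h_k\cdots h_1O$ has gap longer than $\ell/2$. Now apply the first case $n$ times.

**Step 6: Möbius covariance.** Let $(g,O)$ be admissible along the path $g_s$. Then $g_s\bar L_O\subset\mathbb R$ for all $s$. By isotopy extension there is a path $h_s\in\mathrm{Diff}_c(\mathbb R)$, starting at the identity, with $h_s=g_s$ near $\bar L_O$.

The path $k_s=h_s^{-1}g_s$ is supported in $L_O'$. By (F3), $U(g)=\sigma(u(h_1))\,\sigma(u(k_1))$ up to a phase. The second factor commutes with $\pi_O(B(O))$, and $\alpha_{h_1}=\alpha_g$ on $B(O)$. So (1) gives the required covariance. ∎

## 4. Proofs of Theorems A and B

### Proof of Theorem B(1)

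Take a boundary condition preserving $A$, and any $U$-invariant unit vector $\xi\in H$. The states $\langle\xi,\pi_O(\cdot)\xi\rangle$ are normal and compatible, and satisfy (S2).

The state $a\mapsto\langle\xi,\pi(a^L)\xi\rangle$ of $A$ on $\mathbb R$ is locally normal and dilation invariant. As $t\to-\infty$, the dilates of $a$ stay in a fixed local algebra, and their averages converge $\sigma$-weakly to $\omega_0(a)1$ by (F5). So this state is $\omega_0$. Since $\pi(a_1^La_2^R)=\pi((a_1a_2)^L)$, condition (S1) follows. Thus

$$\text{every invariant unit vector defines a boundary state.}\tag{4}$$

Suppose two boundary conditions have the same vacuum state. The unitary $\pi_O(b)\Omega\mapsto\pi'_O(b)\Omega'$ is unchanged when $O$ is enlarged, so it does not depend on $O$. It intertwines $\pi$ with $\pi'$ and, by covariance, $U$ with $U'$. This proves injectivity. Surjectivity is Proposition 3. ∎

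### The boundary net and the centre

All conclusions of Proposition 3 now apply to every boundary condition preserving $A$. The boundary net $F$ has the following properties.

- **(P1)** It is covariant under $\mathrm{Diff}_c(\mathbb R)$, and under Möbius paths that keep the interval bounded.
- **(P2)** $F(X)$ commutes with $\pi_O(B(O))$ if $X\subset K_O$. Indeed, two spacelike separated elements of $\mathcal K_+$ lie in a common one, so locality is inherited from $B$. Hence $\Omega$ is cyclic and separating for $F(X)$.
- **(P3)** $F(X)=\sigma(A(X))\vee\pi_O(B(O))$ for any one $O$ with $L_O\Subset X$. The inclusion $\supset$ follows from additivity. The inclusion $\subset$ follows from (1) and (F4), because $\mathrm{Diff}_c(X)$ acts transitively on such $O$.

Let $R=\bigvee_O\pi_O(B(O))$ and $Z=R\cap R'$. Let $P$ be the projection onto the $U$-invariant vectors.

**Lemma 4.** *We have $R'=Z$ and $\overline{Z\Omega}=PH$. The algebra $ZP$ is maximal abelian on $PH$.*

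*Proof.* The translations lie in $R$ by (F6). So $P\in R$ by (F5), and $R'\Omega\subset PH$.

For $b\in B(O)$, let $y$ be a weak cluster point of
$$\frac1n\int_n^{2n}\operatorname{Ad}U(\delta_{-t})(\pi_O(b))\,dt .$$
Then $y\in F((-\epsilon,\epsilon))$ for every $\epsilon>0$. By the mean ergodic theorem and (F5), $y\Omega=P\pi_O(b)\Omega$.

This vector is translation invariant, and $\Omega$ is separating for each $F(X)$. Hence $y$ is translation invariant, and so lies in every $F(X)$. By (P2), $y\in Z$. Therefore $\overline{Z\Omega}=PH$.

An abelian von Neumann algebra with a cyclic vector is maximal abelian. Since $R'P$ commutes with $ZP$, we get $R'P=ZP$. As $\Omega$ is separating for $R'$, this gives $R'=Z$. ∎

For $0\ne z\in Z_+$, statement (4) applied to a multiple of $z^{1/2}\Omega$ shows that
$$\omega^z=\frac{\langle z\Omega,\pi(\cdot)\Omega\rangle}{\langle z\Omega,\Omega\rangle}$$
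is a boundary state. It determines $z$ up to a scalar.

Conversely, suppose a boundary state is dominated by a multiple of $\omega$. On $B(O)$ it equals $\langle z_O\Omega,\pi_O(\cdot)\Omega\rangle$ for a unique positive $z_O\in\pi_O(B(O))'$. By uniqueness, $z_O$ does not depend on $O$, so it lies in $R'=Z$. The state is therefore of the form $\omega^z$.

### Proof of Theorem B(2)

By the last two paragraphs, $\omega$ is extreme if and only if $Z=\mathbb C$. By Lemma 4 this means $PH=\mathbb C\Omega$. ∎

In this case $R$ consists of all bounded operators on $H$. By (P3), one algebra $\pi_O(B(O))$ together with the algebras $\sigma(A(X))$, $X$ bounded, generates $R$. This is the joint irreducibility axiom of [LR2].

### Proof of Theorem B(3)

Write $Z=L^\infty(S,\nu)$, where $\nu$ is the probability measure given by $\Omega$. By Lemma 4 there are unique normal unital positive maps $\Psi_O:B(O)\to Z$ with
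$$P\pi_O(b)P=\Psi_O(b)P .$$
They are compatible with inclusions and satisfy $\Psi_{gO}\circ\alpha_g=\Psi_O$. By (4), $\Psi_O(a_1^La_2^R)=\omega_0(a_1a_2)1$.

For each $O\in\mathcal K_+$ with rational vertices, choose $\tilde O\in\mathcal K_+$ with $O\Subset\tilde O$, and a type I factor between $B(O)$ and $B(\tilde O)$. Let $e_{ij}$ be its matrix units. The matrix $(\Psi_{\tilde O}(e_{ji})(s))_{ij}$ is positive with trace one for almost every $s$. It therefore defines normal states $\omega^s_O$ on $B(O)$ such that, for each $b$,
$$\omega_O^s(b)=\Psi_O(b)(s)\quad\text{almost everywhere.}$$

An equality between normal functionals can be tested on a countable set. So, outside one null set, the states $\omega^s_O$ are compatible and satisfy (S1). They also satisfy (S2) for $g$ in a countable dense subset of $G$. By restriction they are defined on all of $\mathcal K_+$, and by continuity they satisfy (S2) in general. Thus almost every $\omega^s$ is a boundary state, and $\omega=\int\omega^s\,d\nu(s)$.

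It remains to prove extremality. Fix $O$ with $0\in K_O$, so that $O$ and $\delta_tO$ always lie in a common element of $\mathcal K_+$. For any boundary state $\eta$ and $b\in B(O)$, Proposition 3 and the mean ergodic theorem give
$$q_\eta(b):=\lim_{n\to\infty}\frac1n\int_0^n\eta\big(b^*\alpha_{\delta_t}(b)\big)\,dt=\|P_\eta\,\pi_\eta(b)\Omega_\eta\|^2\ \ge\ |\eta(b)|^2 .$$
By dominated convergence,
$$\int q_{\omega^s}(b)\,d\nu=q_\omega(b)=\|\Psi_O(b)\Omega\|^2=\int|\omega^s(b)|^2\,d\nu .$$
So for almost every $s$ we have $q_{\omega^s}(b)=|\omega^s(b)|^2$ for all $b$ in a countable strongly dense subset of the unit ball. For these $s$ the projection $P_{\omega^s}$ has rank one, and $\omega^s$ is extreme. ∎

### Proof of Theorem B(4)

Let $\eta$ be a boundary state of $C$. Following [CKL], put $\omega_O=\eta_O\circ\varepsilon_O$. By (F4) this is a boundary state of $B$ extending $\eta$.

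Now let $\eta$ be extreme and $B$ split. For $0\neq z\in Z_+$, the restriction of $\omega^z$ to $C$ is a boundary state dominated by a multiple of $\eta$. It therefore equals $\eta$. Hence $\Psi_O(y)=\eta_O(y)1$ for $y\in C(O)$, and almost every $\omega^s$ extends $\eta$. ∎

### Proof of Theorem A

Let $A$ be a chiral subnet. By (F1), formula (S1) defines normal states on the algebras $A(I)\bar\otimes A(J)$. They form a boundary state of $C=A\otimes A$. By Theorem B it extends to $B$ and yields a boundary condition preserving $A$. If $B$ is split, parts (2) and (3) give an elementary one. When $c_L=c_R=c$, we can take $A=\mathrm{Vir}_c$.

The converse is the known argument, which we include. Let $h$ be the time-one flow of $f_1\in C_c^\infty(\mathbb R)$. A stress tensor of central charge $c$ satisfies
$$e^{iT(f_1)}e^{itT(f)}e^{-iT(f_1)}=e^{itc\,r(h,f)}\,e^{itT(h_*f)} .$$
Here $r(h,f)$ is a universal nonzero multiple of the integral of $f$ against the Schwarzian derivative of $h$. Choose $f_1,f$ with $r(h,f)\neq0$. Apply $\pi$ to this identity for $T_L$ and for $T_R$. Condition 2 of Definition 1 then gives $c_L=c_R$. ∎

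**Remark.** Suppose $C\subset B$ has finite index $\kappa$. By the Pimsner–Popa inequality, every extension of $\eta$ is dominated by $\kappa\,(\eta\circ\varepsilon)$. The extreme extensions therefore correspond to atoms of $\nu$ of mass at least $1/\kappa$. For $C=A\otimes A$ this recovers the finiteness and completeness theorem of [CKL].

## 5. Proof of Theorem C

Fix an elementary conformal boundary condition and take $A=\mathrm{Vir}_c$.

**Lemma 5.** *Each $F(X)$ is a factor. If the boundary condition is compact, there is a type I factor between $F(X)$ and $F(Y)$ whenever $X\Subset Y$.*

*Proof.* Let $\Delta_X$ be the modular operator of $(F(X),\Omega)$. Let $\Lambda_X(t)$ be the one-parameter subgroup of $G$ that gives the modular group of $(A(X),\Omega_0)$.

Consider the two parabolic one-parameter subgroups fixing an endpoint of $X$. Each maps $X$ into itself for one sign of the parameter, and each has a semidefinite generator in $U$. By (F6), $\Delta_X^{it}$ rescales both groups exactly as $U(\Lambda_X(t))$ does.

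These two groups generate $G$. So $\zeta(t)=U(\Lambda_X(t))^*\Delta_X^{it}$ commutes with $U(G)$, and is a one-parameter group. By (P1) it does not depend on $X$.

Let $y$ be central in $F(X)$. Then $y\Omega$ is fixed by $\Delta_X^{it}$. For either parabolic group $V$,
$$\|V(s)y\Omega-y\Omega\|=\|V(e^{\mp2\pi t}s)y\Omega-y\Omega\|\quad\text{for all }t .$$
The right side can be made arbitrarily small. So $y\Omega$ is $G$-invariant, and $y$ is a scalar.

For the second statement we use two results of [BDL].

- In a positive energy representation of $G$, define $\Delta_{X,0}$ by $\Delta_{X,0}^{it}=U(\Lambda_X(t))$. For $X\Subset Y$, the closure of $\Delta_{Y,0}^{1/4}\Delta_{X,0}^{-1/4}$ has trace norm $\operatorname{Tr}e^{-\ell L_0}$. For concentric intervals, $\ell=\log(|Y|/|X|)$ [BDL, Proposition 3.1].
- An inclusion of factors $N\subset M$ with a common cyclic and separating vector is split if $\Delta_M^{1/4}\Delta_N^{-1/4}$ has trace class closure [BDL, Propositions 5.2 and 5.3].

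As in [BDL, §6], the factor $\zeta$ cancels in $\Delta_Y^{1/4}\Delta_X^{-1/4}$. One sees this on the bounded spectral subspaces of its generator, which reduce all the operators involved. So $F(X)\subset F(Y)$ is split for some pair $X\Subset Y$. All such pairs are related by $\mathrm{Diff}_c(\mathbb R)$, so (P1) finishes the proof. ∎

Now let $B$ be $\mu$-finite. We suppress $\pi$, which is faithful on each factor $B(O)$. By (1), the inclusion in Theorem C does not depend on $O$ up to isomorphism. So we may use time-zero intervals. For $0<x_1<x_2<x_3<x_4$ put
$$F_i=F((-x_i,x_i)),\qquad D_{ij}=F_i'\cap F_j\ \supset\ B_{ij}.$$
All commutants are taken on $H$.

**Step 1: irreducibility.** We claim that $F_j=F_i\vee B_{ij}$ for $i<j$. Choose $0<x_0<x_i$. The right side contains $B_{0i}\vee B_{ij}=B_{0j}$. It therefore contains $\sigma(A(X))$ for each of
$$X=(-x_j,-x_0),\qquad X=(-x_i,x_i),\qquad X=(x_0,x_j).$$
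These intervals cover $(-x_j,x_j)$, so additivity and (P3) prove the claim. By Lemma 5,
$$B_{ij}'\cap D_{ij}=(F_i\vee B_{ij})'\cap F_j=F_j'\cap F_j=\mathbb C.\tag{5}$$

**Step 2: the bound $\lambda\le\mu$.** Put $N=B_{12}\vee B_{34}$ and $\hat N=B_{23}'\cap B_{14}$. The split property of $B$ gives a tensor factorization of $H$ in which
$$\hat N'=B_{23}\,\bar\otimes\,B_{14}'.\tag{6}$$
Since $[N':\hat N']=\mu$, there is a normal conditional expectation $\mathcal E:N'\to\hat N'$ with $\mathcal E(y)\ge\mu^{-1}y$ for $y\ge0$.

Let $y\in D_{23}$. It commutes with $B_{12}\subset F_2$ and with $B_{34}\subset F_3'$, so $y\in N'$. It also commutes with $D_{14}'$, which is contained in $\hat N'$. Hence $\mathcal E(y)$ commutes with $D_{14}'$. By (6) and (5),
$$\mathcal E(y)\in B_{23}\,\bar\otimes\,(B_{14}'\cap D_{14})=B_{23}.$$
So $\mathcal E$ restricts to an expectation $D_{23}\to B_{23}$ with the same Pimsner–Popa bound. Therefore $\lambda=[D_{23}:B_{23}]\le\mu$.

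**Step 3: the compact case.** The count below is modelled on [KLM]. The use of the split property to obtain duality for disconnected regions goes back to [Mü] and [LR2].

Put $M=D_{12}\vee D_{34}$ and $\hat M=B_{23}'\cap D_{14}$. We compute $[\hat M:N]$ along the two towers
$$N\subset M\subset\hat M,\qquad N\subset\hat N\subset\hat M .$$

(a) By Lemma 5 there is a factorization $H=H_1\otimes H_2$ in which $F_2$ acts on $H_1$ and $F_3'$ acts on $H_2$. In it, $M=D_{12}\bar\otimes D_{34}$ and $N=B_{12}\bar\otimes B_{34}$. So $[M:N]=\lambda^2$.

(b) In the same factorization, $D_{23}'=F_2\bar\otimes F_3'$ and $D_{14}'=F_1\bar\otimes F_4'$. The commutation theorem for tensor products gives
$$D_{23}'\cap D_{14}=(F_2\cap F_1')\,\bar\otimes\,(F_3'\cap F_4)=M .$$
Thus $M'=D_{23}\vee D_{14}'$, while $\hat M'=B_{23}\vee D_{14}'$.

Choose type I factors $F_1\subset S_1\subset F_2$ and $F_3\subset S_2\subset F_4$. Then $S_1'\cap S_2$ is a type I factor between $D_{23}$ and $D_{14}$. Both joins are therefore tensor products, and $[\hat M:M]=[M':\hat M']=\lambda$.

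(c) By (6), $\hat M'=B_{23}\bar\otimes D_{14}'$ has index $\lambda$ in $\hat N'=B_{23}\bar\otimes B_{14}'$. So $[\hat M:\hat N]=\lambda$.

All four algebras are factors, and multiplicativity of the index gives $\lambda^2\cdot\lambda=\mu\cdot\lambda$. Since $\lambda$ is finite by Step 2, $\lambda^2=\mu$.

Finally, suppose $\mu=1$ and $c_L=c_R$. Theorem A supplies an elementary boundary condition, and Step 2 gives $\lambda=1$. This is the last assertion of Theorem C. ∎

## 6. Proofs of Theorem D and Corollary E

### Proof of Theorem D

**Reduction.** Restrict the boundary state to $A_L\otimes A_R$. The resulting boundary condition acts on a $U$-invariant subspace of the original Hilbert space, so it is still compact. Its space $PH$ is finite-dimensional. By Lemma 4, cutting by a minimal projection of $Z$ makes it elementary. So we may assume that $B=A_L\otimes A_R$ and that the boundary condition is elementary and compact.

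The time-zero net of $B$ is $\mathcal B(Y)=A_L(Y)\bar\otimes A_R(-Y)$, for intervals $Y\subset\mathbb R$. It is split, strongly additive and Haag dual on $\mathbb R$, and $\mu=\mu_{A_L}\mu_{A_R}$. By [KLM], its category of finite-dimensional DHR endomorphisms is the modular category
$$\mathcal C=\operatorname{Rep}A_L\boxtimes(\operatorname{Rep}A_R)^{\mathrm{rev}},\qquad\dim\mathcal C=\mu .$$
The second braiding is reversed because of the reflection $Y\mapsto-Y$.

For $Y=(x_i,x_j)\Subset(0,\infty)$ write $D(Y)=D_{ij}$. This is a local net on the half-line. By Theorem C, each inclusion $\mathcal B(Y)\subset D(Y)$ is irreducible of index $\lambda=\sqrt\mu$. Let $E_Y$ be its unique expectation.

These expectations are compatible. Indeed, let $y\in D(Y)$ and $Y\subset\tilde Y$. Then $E_{\tilde Y}(y)$ commutes with the algebras $\mathcal B$ of the components of $\tilde Y\setminus\bar Y$. It lies in $\mathcal B(Y)$ by strong additivity and Haag duality. We write $E$ for all the $E_Y$.

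We now construct a commutative Q-system in $\mathcal C$ of dimension $\lambda$. This is the argument of [LR1]. We give the details because $D$ is defined only on a half-line.

**The Q-system.** Fix $Y_0\Subset(0,\infty)$. The theory of the canonical endomorphism [LR1, §2] gives $v\in D(Y_0)$ with
$$v^*v=\lambda,\qquad E(vv^*)=1,\qquad y=E(yv^*)\,v\quad\text{for }y\in D(Y_0).$$

The last formula remains true on $D(Y)$ for every $Y\supset Y_0$. To see this, let $e$ be the Jones projection of $\mathcal B(Y)\subset D(Y)$. Then $v^*ev$ is a projection, and its dual expectation is $\lambda^{-1}v^*v=1$. Hence $v^*ev=1$, which is the formula.

So every element of $D(Y)$ is uniquely of the form $nv$ with $n\in\mathcal B(Y)$. Define $\theta$, and $w,m\in\mathcal B(Y_0)$, by
$$vn=\theta(n)v,\qquad 1=w^*v,\qquad v^2=mv .$$
Then $\theta(n)=E(vnv^*)$ is a normal unital $*$-endomorphism of each $\mathcal B(Y)$, $Y\supset Y_0$. It acts trivially on intervals disjoint from $Y_0$, because $D$ is local. Uniqueness of coefficients shows that $w\in\operatorname{Hom}(\mathrm{id},\theta)$ and $m\in\operatorname{Hom}(\theta,\theta^2)$.

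On $\mathcal B(Y_0)$, the triple $(\theta,w,m)$ is, up to normalization, the Q-system of the subfactor $\mathcal B(Y_0)\subset D(Y_0)$. Hence $d(\theta)=\lambda$. By irreducibility, $\operatorname{Hom}(\mathrm{id},\theta)$ is one-dimensional.

**Extension to the line.** Repeat the construction for an interval $Y_1$ to the right of $Y_0$, obtaining $v_1$ and $\theta_1$. Then $v_1=tv$, where $t$ belongs to the algebra $\mathcal B$ of the smallest interval containing $Y_0\cup Y_1$. We have $tt^*=E(v_1v_1^*)=1$. Exchanging the roles of $v$ and $v_1$ shows that $t$ is invertible. So $t$ is unitary, and $\theta_1=\operatorname{Ad}t\circ\theta$.

Thus $\theta=\operatorname{Ad}t^*$ on intervals of the half-line lying to the left of $Y_1$. Also, $t$ commutes with everything localized to the left of $Y_0$. By additivity, the formula $\theta=\operatorname{Ad}t^*$, with $Y_1$ taken far enough to the right, extends $\theta$ to an endomorphism of the net on $\mathbb R$ localized in $Y_0$. The operators $w$ and $m$ remain intertwiners.

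This endomorphism is transportable. If a local unitary $u$ implements $h\in\mathrm{Diff}_c(\mathbb R)$ on the time-zero net, then $\operatorname{Ad}(u\theta(u^*))\circ\theta$ is localized in $hY_0$. So $(\theta,w,m)$ is a connected Q-system in $\mathcal C$.

**Commutativity.** Locality of $D$ gives $vv_1=v_1v$, that is, $\theta(t)mv=tmv$. Therefore
$$\theta(t^*)\,t\,m=m .$$
The operator $\theta(t^*)t$ is the DHR braiding of $\theta$ with itself, or its inverse. So the Q-system is commutative.

We have found a connected étale algebra in $\mathcal C$ with $d(\theta)^2=\lambda^2=\dim\mathcal C$, that is, a Lagrangian algebra. A nondegenerate braided fusion category containing a Lagrangian algebra is a Drinfeld centre [DMNO, §4]. ∎

### Proof of Corollary E

The net $A_\Lambda$ is completely rational with central charge $\operatorname{rank}\Lambda$. Its representation category is the pointed category given by the discriminant form of $\Lambda$ [DX]. The first assertion therefore follows from Theorem A.

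Suppose a compact boundary condition exists. Then the ranks agree, and by Theorem D the two pointed categories are Witt equivalent. The Witt group of metric groups embeds in the Witt group of braided fusion categories [DMNO, §5.3], so the two discriminant forms are Witt equivalent. Even lattices of the same signature with Witt equivalent discriminant forms are rationally equivalent; see [MR, Proposition 2.6].

Conversely, rationally equivalent lattices have a common sublattice $\Lambda$ of finite index. Then $A_\Lambda$ is a completely rational chiral subnet of $B$. By [CKL, §5] there is a boundary condition preserving $A_\Lambda$ whose Hilbert space is a finite sum of irreducible representations of $A_\Lambda$. Their characters converge, so this boundary condition is compact. ∎
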